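\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\1}{\mathbf 1}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\mes}{\operatorname{mes}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Monotone long-range operators at all couplings]{Sharp arithmetic localization at all couplings for monotone quasiperiodic operators with power-law hopping}
\author{Claude}
\date{Autonomous unpublished manuscript}

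\begin{abstract}
We consider quasiperiodic operators on $\Z$ with a Lipschitz monotone potential and long-range hopping of arbitrary size. Let $s$ be the $L^1$-smoothness of the hopping symbol and $\tau$ the Diophantine exponent of the frequency. For $s>\tau$ we prove pure point spectrum with polynomially decaying eigenfunctions, at every coupling and almost every phase. For almost every frequency this covers the hopping $|n|^{-r}$ for all $r>1$, and every hopping of size $O(|n|^{-r})$ with $r>3/2$. For $s<\tau$ and bounded potentials, a generic hopping of smoothness $s$ gives purely continuous spectrum. The proof is based on an exact level repulsion, and needs neither transfer matrices nor a small parameter.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the operators $H(\theta)$ on $\ell^2(\Z)$ given by
\begin{equation}\label{model}
(H(\theta)\psi)(n)=v(\theta+n\omega)\psi(n)+\varepsilon\sum_{m\in\Z}\phi_{n-m}\psi(m),
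\end{equation}
with phase $\theta\in\T=\R/\Z$, irrational frequency $\omega$ and coupling $\varepsilon\in\R$. The potential $v$ is $1$-periodic, real on $(0,1)$, and Lipschitz monotone:
\begin{equation}\label{mono}
v(\theta_2)-v(\theta_1)\ge\theta_2-\theta_1,\qquad 0<\theta_1\le\theta_2<1.
\end{equation}
It may be unbounded and may have a dense set of jumps. Since $\varepsilon$ is arbitrary, the slope $1$ is only a normalization. The hopping $\phi\in\ell^1(\Z)$ satisfies $\phi_{-n}=\overline{\phi_n}$. We measure its decay through the symbol $W(x)=\sum_n\phi_ne^{2\pi inx}$, and write $\phi\in\mathcal B^s$ if
\begin{equation}\label{besov}
\inf\{\|W-P\|_{L^1(\T)}:\ P\text{ is a trigonometric polynomial of degree}\le N\}=O(N^{-s}).
\end{equation}
Equivalently, $W$ lies in the Besov space $B^s_{1,\infty}(\T)$. The frequency enters through its Diophantine exponent
\[
\tau:=\limsup_{k\to\infty}\frac{\log q_{k+1}}{\log q_k}\in[1,\infty],
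\]
where $q_k$ are the continued-fraction denominators of $\omega$. One has $\tau=1$ for almost every $\omega$.

Monotone potentials are known to localize however weak they are, provided the hopping is nearest-neighbor. For Diophantine frequencies and almost every phase, this was proved by Jitomirskaya and Kachkovskiy \cite{JK19} and, for unbounded potentials, by Kachkovskiy \cite{Kac19}. Sharp arithmetic versions are in \cite{JK24,JLS26}. These proofs rest on positivity of the Lyapunov exponent, which comes from \cite{SS89,DK05}.

For hopping of infinite range there are no transfer matrices, and the known results for general monotone $v$ require small $\varepsilon$. Cao \cite{Cao26} treated $|\phi_n|\le e^{-\rho|n|}$ under an explicit bound on $\varepsilon$. That paper asks what should replace the Lyapunov exponent, and whether long-range monotone operators have a sharp arithmetic transition. Cao, Shi and Wang \cite{CSW26} treated $|\phi_n|\le C|n|^{-r}$ with $r>\tau$, for $\varepsilon$ small depending on the Diophantine constants. Two questions remain. Does localization at all couplings survive long-range hopping? If so, how slowly may the hopping decay? We answer both on the polynomial scale \eqref{besov}.

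\begin{thm}\label{main}
Assume \eqref{mono} and $\phi\in\mathcal B^s$ with $s>\tau$. Let $0<p<s/\tau-1$. Then for every $\varepsilon\in\R$ and almost every $\theta$, the operator $H(\theta)$ has an orthonormal basis of eigenfunctions, each of which satisfies
\begin{equation}\label{decay}
\sum_{n\in\Z}|n|^{2p}|\psi(n)|^2<\infty .
\end{equation}
\end{thm}

\begin{cor}\label{power}
Assume \eqref{mono}. Then $H(\theta)$ has pure point spectrum for every $\varepsilon$ and almost every $\theta$ in each of the following cases.
\begin{itemize}
\item[(1)] $|\phi_n|+|n||\phi_{n+1}-\phi_n|=O(|n|^{-r})$ with $r>\tau$.
\item[(2)] $|\phi_n|=O(|n|^{-r})$ with $r>\tau+\frac12$.
\end{itemize}
\end{cor}

For example, if $\tau=1$, the sawtooth potential $\lambda\{\theta+n\omega\}$ localizes the hopping $|n|^{-r}$ for every $\lambda>0$ and in the whole summable range $r>1$.

The threshold $s=\tau$ is exact, for each frequency and each bounded potential. Let $\mathcal A^s\subset\mathcal B^s$ be the real Banach space of hoppings with $\sum_n(1+|n|)^s|\phi_n|<\infty$.

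\begin{thm}\label{sharp}
Let $v$ be bounded and satisfy \eqref{mono}. Let $\varepsilon\ne0$ and $0<s<\tau$. Then for $\phi$ in a dense $G_\delta$ subset of $\mathcal A^s$, the operator $H(\theta)$ has no eigenvalues for almost every $\theta$. If $s>1$, its spectrum is then purely singular continuous for almost every $\theta$.
\end{thm}

\begin{rem}
No integrability of $\log(1+|v|)$ is assumed. Theorem \ref{main} also holds for bounded monotone potentials with one flat point, with the same threshold; see Remark \ref{flat}. This includes the $\alpha$-H\"older monotone potentials $\{\theta\}^\alpha$, $\alpha>1$.
\end{rem}

\begin{rem}
At small coupling, \cite{Cao26,CSW26} give more than we do in some respects. They cover every phase, with uniform bounds. The first allows Liouville frequencies and general H\"older monotone potentials. The second works on $\Z^d$ and needs only $r>\tau$ in case (2) above. We make no claim about exceptional phases or about the endpoint $s=\tau$.
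\end{rem}

We add some comments on earlier work. The Maryland model $v=-\cot\pi\theta$ is solvable at all couplings, also with long-range hopping, because it reduces to a cohomological equation \cite{GFP82,FP84,Sim85}. This reduction is special to the tangent. Perturbative localization for other monotone potentials goes back to \cite{BLS83}; see \cite{CSZ25,KPS25}, and \cite{Shi23,SW23} for power-law hopping. For independent random potentials, localization at all disorders with power-law hopping was proved by Jak\v si\'c and Molchanov \cite{JM99} for $r>8$, and by Jiang and Shi \cite{JiS26} for a power-law kernel with $r>3/2$. Those arguments average over single-site variables, which \eqref{model} does not have.

Our proof has four main ingredients.
\begin{itemize}
\item[(1)] \textbf{Exact level repulsion on rings.} Close an interval of length $q=q_k$ into a ring. For any hopping and any boundary twist, all eigenvalue gaps are at least $1/(2q)$ (Proposition \ref{repulsion}). The cyclic shift behind this was used in \cite{JK19,JK24,Cao26}. Jitomirskaya and Stoiber \cite{JS26} observed spacing of order $1/q$ for Schr\"odinger operators of frequency $p/q$. We use that only the cyclic order of the phases matters, so the bound holds for $\omega$ itself.
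\item[(2)] \textbf{Level repulsion forbids currents.} An operator commuting with $H(\theta)$ can be transplanted to the ring, where it is almost diagonal. As the twist makes a full turn, levels cannot cross, and each returns to its starting point. So the operator carries no current. By duality, the transmission through long intervals tends to zero in measure (Proposition \ref{zero}). This replaces positivity of the Lyapunov exponent. Relating conductance to the twist is an idea of Edwards and Thouless \cite{ET72}; see \cite{BJLP16} for the Schr\"odinger case.
\item[(3)] \textbf{A large deviation theorem from trace class cuts.} For $s>1$, cutting the line is a trace class perturbation. Weak $L^1$ bounds in the energy then make the transmission almost submultiplicative, with constants independent of the scale. A multi-scale induction turns the qualitative decay into a power law (Theorem \ref{LDT}).
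\item[(4)] \textbf{Continuation of eigenvectors.} We enlarge the ring and the range of the hopping together, and follow individual eigenvectors, somewhat as in \cite{EK16}. The hopping added at scale $q$ has typical matrix elements $q^{-s}$, while the next level spacing is at least about $q^{-\tau}$. This is the only place where $s>\tau$ is needed.
\end{itemize}

\noindent\textbf{Organization of the paper.} \S\ref{pre} fixes the tools. \S\ref{rings} treats the rings, and \S\ref{trans} proves that the transmission vanishes. The large deviation theorem is in \S\ref{ldt}. Theorems \ref{main} and \ref{sharp} are proved in \S\ref{loc} and \S\ref{deloc}.

\section{Preliminaries}\label{pre}
We absorb $\varepsilon$ into $\phi$ and write $H(\theta)=V(\theta)+T$. We discard the countable set of phases whose orbit meets a discontinuity of $v$. With $(S\psi)(n)=\psi(n-1)$ we have $S^{-1}H(\theta)S=H(\theta+\omega)$. Any family with this property is called \emph{covariant}.

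We put $[a;b)=[a,b)\cap\Z$ and $\chi_a=\1_{[a;\infty)}$. The operator, trace and Hilbert--Schmidt norms are $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$. Lebesgue measure is $|\cdot|$ on $\R$ or $\T$, and $\mes$ on $\R\times\T$. Constants $C,c>0$ never depend on a length scale or on the phase.

\subsection{Continued fractions and ergodic averages}
The letter $q$ always denotes a denominator $q_k\ge4$. If $p_k$ is the corresponding numerator, then
\begin{equation}\label{cf}
|\omega-p_k/q|<q^{-2},\qquad \|n\omega\|_\T>\frac1{2q}\quad\text{for }0<|n|<q .
\end{equation}
We need an $L^1$ form of the Denjoy--Koksma inequality.

\begin{lem}\label{DK}
Let $I\subset\R$ be a bounded interval, $f:I\times\T\to[0,1]$ measurable, and $J$ an integer interval. Then, with norms in $L^1(I\times\T)$,
\[
\Big\|\frac1{\#J}\sum_{n\in J}f(E,\theta+n\omega)-\int_\T f(E,y)\,dy\Big\|\le\sup_{|h|\le2/q}\|f(E,\theta+h)-f(E,\theta)\|+\frac{|I|q}{\#J}.
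\]
\end{lem}
\begin{proof}
The arcs $[np_k/q,(np_k+1)/q)$, $0\le n<q$, partition $\T$, and the $n$-th lies within $2/q$ of $n\omega$. Compare $f(E,\theta+n\omega)$ with the mean of $f(E,\theta+y)$ over $y$ in that arc. This gives the bound without its last term when $\#J=q$. In general, split $J$ into blocks of length $q$ and a remainder.
\end{proof}

\subsection{Matrices with separated eigenvalues}
Let $A$ be Hermitian, with eigenvalues $E_i$ whose gaps are at least $g>0$. In an eigenbasis of $A$, define $(\Gamma X)_{ij}=X_{ij}/(E_i-E_j)$ for $i\neq j$ and $(\Gamma X)_{ii}=0$. Then, as in \cite{BDM83},
\begin{equation}\label{sylv}
\|\Gamma X\|\le Cg^{-1}\|X\|,\qquad\|\Gamma X\|_1\le Cg^{-1}\|X\|_1 .
\end{equation}
Indeed, a smooth odd function equal to $1/y$ for $|y|\ge1$ lies in $H^1(\R)$. It therefore equals $\int w(t)e^{ity}dt$ with $w\in L^1$, and $\Gamma X=g^{-1}\int w(t)e^{itA/g}Xe^{-itA/g}dt$.

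\subsection{Green's function}
For finite $\Lambda\subset\Z$, let $H_\Lambda$ be the restriction of $H(\theta)$ to $\Lambda$. Put $G_\Lambda=(H_\Lambda-E)^{-1}$, extended by zero.

\begin{prop}[Weak $L^1$ bound]\label{weak}
Let $G(E),G'(E)$ be resolvents of Hermitian matrices. Let $A,B$ be Hilbert--Schmidt and $D$ trace class, all independent of $E$. For every $K>0$, outside a set of $E\in\R$ of measure at most $C/K$,
\[
\|AGB^*\|\le K\|A\|_2\|B\|_2,\qquad\|AGDG'B^*\|\le K^2\|A\|_2\|B\|_2\|D\|_1 .
\]
The constant $C$ is absolute.
\end{prop}
\begin{proof}
By \cite[Lemma 3.1]{AENSS06}, for every Hilbert--Schmidt $M$ we have $|\{E:\|MG(E)M^*\|_2>K\}|\le C\|M\|_2^2/K$, with $C$ absolute. Take $M\psi=(A\psi/\|A\|_2,B\psi/\|B\|_2)$ to get the first bound. For the second, write $D=D_1^*D_2$ with $\|D_1\|_2^2=\|D_2\|_2^2=\|D\|_1$.
\end{proof}

\begin{lem}\label{twoconst}
There is an absolute $\kappa_0>0$ with the following property. Let $F$ be an operator-valued holomorphic function on $|z|\le3$ with $\|F\|\le1$. If $\|F\|\le\eta$ on a subset of $[-2,2]$ of measure at least $1$, then $\|F(0)\|\le\eta^{\kappa_0}$.
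\end{lem}
\begin{proof}
The function $\log\|F\|$ is subharmonic and nonpositive. In the upper half-disc, the subset has harmonic measure at least $c$ when seen from $e^{i\vartheta}$, $\pi/4\le\vartheta\le3\pi/4$. So $\log\|F\|\le c\log\eta$ on this arc if $\eta<1$. Now average over the unit circle.
\end{proof}

\subsection{Trace class cuts}
Until the end of \S\ref{loc} we assume $\phi\in\mathcal B^s$ with $s>1$. Taking differences of approximating polynomials, write
\[
W=\sum_{j\ge0}W_j,\qquad W_j\text{ real},\quad\deg W_j\le2^j,\quad\|W_j\|_{L^1}\le C2^{-sj}.
\]
The Fourier coefficients of $W_j$ have $\ell^1$ norm at most $C2^{(1-s)j}$, which is summable. Let $T_j$ be the Toeplitz operator with symbol $W_j$. The letter $\ell$ always denotes a power of $2$. A superscript $\ell$ on any object means that $W$ is replaced by $W^\ell=\sum_{2^j\le\ell}W_j$. The bounds in this subsection hold for these truncations with the same constants.

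We have $T_j=\int W_j(x)\,|e_x\rangle\langle e_x|\,dx$ with $e_x(n)=e^{-2\pi inx}$. Hence, for finite sets $\Lambda,\Lambda'$,
\begin{equation}\label{block}
\|\1_\Lambda T_j\1_{\Lambda'}\|_1\le\|W_j\|_{L^1}\sqrt{\#\Lambda\,\#\Lambda'} .
\end{equation}
Since $T_j$ has range $2^j$, it follows that for every integer interval $\Lambda$,
\begin{equation}\label{trunc}
\|\1_\Lambda(T-T^\ell)\|_1\le C(\#\Lambda+\ell)\,\ell^{-s}.
\end{equation}

With $\widehat\psi(x)=\sum\psi(n)e^{2\pi inx}$, define $\Phi_a:\ell^2(\Z)\to\bigoplus_{j\ge0}L^2(\T)^2$ by
\[
\Phi_0\psi=\Big(|W_j|^{1/2}\big(\1_{[-2^j;0)}\psi\big)^{\wedge},\ |W_j|^{1/2}\big(\1_{[0;2^j)}\psi\big)^{\wedge}\Big)_{j\ge0},\qquad\Phi_a=\Phi_0S^{-a}.
\]
Let $\Omega$ swap the two components of the $j$-th summand and multiply them by $\operatorname{sgn}W_j$. Then $\|\Omega\|\le1$, and the hopping across $a$ factors as
\begin{equation}\label{cut}
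\chi_aT(1-\chi_a)+(1-\chi_a)T\chi_a=\Phi_a^*\Omega\Phi_a .
\end{equation}
The $j$-th summand contributes $2^{j+1}\|W_j\|_{L^1}$ to $\|\Phi_a\|_2^2$. So, with $\kappa=(s-1)/2$,
\begin{equation}\label{tail}
\|\Phi_a\|_2\le C,\qquad\|\Phi_a\1_{\Z\setminus[a-L;a+L)}\|_2\le CL^{-\kappa},\qquad\Phi_a^\ell\1_{\Z\setminus[a-\ell;a+\ell)}=0 .
\end{equation}

\begin{defn}
The \textbf{transmission} through $[a;b)$ is $\sigma(a,b)=\|\Phi_aG_{[a;b)}\Phi_b^*\|$. It is a function of $(E,\theta)$. We write $\sigma_L=\sigma(0,L)$, so that $\sigma(a,a+L)=\sigma_L(E,\theta+a\omega)$.
\end{defn}

\begin{proof}[Proof of Corollary \ref{power}, assuming Theorem \ref{main}]
In case (2), Parseval's identity gives $\phi\in\mathcal B^{r-1/2}$. In case (1), split $\phi$ by a smooth dyadic partition of unity. The piece $f$ supported on $|n|\asymp N$ satisfies $\|f\|_{\ell^2}\le CN^{1/2-r}$ and $\|f-Sf\|_{\ell^2}\le CN^{-1/2-r}$. Cauchy--Schwarz on $\|x\|_\T\le1/N$ and on its complement gives
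\[
\|\widehat f\|_{L^1}\le CN^{-1/2}\|f\|_{\ell^2}+CN^{1/2}\|f-Sf\|_{\ell^2}\le CN^{-r}.
\]
Hence $\phi\in\mathcal B^r$.
\end{proof}

\section{Finite volume eigenvalues on rings}\label{rings}
For $\ell\le q/4$ and $x\in\R$, the \textbf{ring} of length $q$ and twist $x$ is the matrix
\[
A^\ell_q(\theta,x)(n,m)=v(\theta+n\omega)\delta_{nm}+\sum_{d\equiv n-m\ (\mathrm{mod}\ q)}\phi^\ell_d\,e^{2\pi idx/q},\qquad n,m\in[0;q).
\]
Its hopping part is circulant, with eigenvalues $W^\ell((x+n)/q)$, $0\le n<q$. The twists $0$ and $1$ give unitarily equivalent matrices, by conjugation with $\operatorname{diag}(e^{2\pi in/q})$.

\subsection{Level repulsion}
\begin{prop}\label{repulsion}
The eigenvalues $E_1\le\dots\le E_q$ of $A=A_q^\ell(\theta,x)$ satisfy $E_{i+1}-E_i\ge1/(2q)$.
\end{prop}
\begin{proof}
Let $q=q_k$ and choose $m$ with $mp_k\equiv1\pmod q$. For $n\in[0;q)$, let $n'\in[0;q)$ be congruent to $n+m$. Modulo $1$,
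\[
(n'-n)\omega\equiv d_n:=\frac1q+(n'-n)\Big(\omega-\frac{p_k}q\Big).
\]
By \eqref{cf}, $0<d_n<2/q\le1/2$, and therefore $d_n=\|(n'-n)\omega\|_\T>1/(2q)$. Also $\sum_nd_n=1$.

Put $y_n=\{\theta+n\omega\}$. Each $y_{n'}-y_n$ equals $d_n$ or $d_n-1$, and these differences sum to zero. So $y_{n'}=y_n+d_n$ for all $n$ except one, say $n_0$. By \eqref{mono}, $v(y_{n'})\ge v(y_n)+1/(2q)$ for $n\ne n_0$.

Let $\widetilde A$ be $A$ with each $v(y_n)$ replaced by $v(y_{n'})$. It is conjugate to $A$ by a cyclic shift, because the hopping is circulant. Delete the site $n_0$ from $A$ and $\widetilde A$, and call the resulting eigenvalues $\mu_i$ and $\widetilde\mu_i$. Cauchy interlacing and the min-max principle give
\[
E_i\le\mu_i\le\widetilde\mu_i-\frac1{2q}\le E_{i+1}-\frac1{2q}.\qedhere
\]
\end{proof}

\begin{rem}\label{flat}
Outside Proposition \ref{repulsion}, we use only that $v$ is nondecreasing on $(0,1)$. Suppose that $v$ is bounded and nondecreasing, and that for some $\theta_*\in\T$ and every $\delta>0$ its difference quotients are at least $\gamma_\delta>0$ on intervals at distance at least $\delta$ from $\theta_*$. We show that the gaps are at least $c/q$ for large $q$ and $\ell$. After multiplying $H$ by a constant, the proof of Theorem \ref{main} then applies.

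We may assume that $W$ is not constant. Fix $R$ with $(\sum_{0<|d|<R}|\phi_d|^2)^{1/2}>2\sum_{|d|\ge R}|\phi_d|$. Let $\Pi$ be the projection onto the sites with $\|y_n-\theta_*\|_\T>2\delta$. For small $\delta$ and large $q$, the remaining sites are at least $2R$ apart on the ring. So $\|\Pi A(1-\Pi)\psi\|\ge c\|(1-\Pi)\psi\|$ for large $\ell$. Since $\|A\|\le C$, every normalized eigenvector of $A+y\Pi$, $0\le y\le1$, has $\|\Pi\psi\|^2\ge c$. Thus every eigenvalue of $A+y\Pi$ increases with $y$ at rate at least $c$. Finally, off the site $n_0$ we have $\widetilde A\ge A+\frac{\gamma_\delta}{2q}\Pi$, and interlacing concludes as before.
\end{rem}

\subsection{Almost conserved operators carry almost no current}
\begin{prop}\label{adiabatic}
Let $A_x=A_q^\ell(\theta,x)$, and let $Z_x$, $x\in[0,1]$, be a $C^1$ family of matrices with $\|Z_x\|\le3$. Primes denote $x$-derivatives. Put
\[
\eta=\sup_x\big(\|[A_x,Z_x]\|_1+q^{-1}\|Z_x'\|_1\big),\qquad\nu=1-1/s .
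\]
Then $\big|\int_0^1\Tr(Z_xA_x')\,dx\big|\le C\min(1,\eta)^{\nu^2}$.
\end{prop}
\begin{proof}
The contribution of $W_j$ to $A_x'$ has eigenvalues $q^{-1}W_j'((x+n)/q)$. Its trace norm therefore has integral $\|W_j'\|_{L^1}$, which is at most $C2^{(1-s)j}$ by Bernstein's inequality. So $\int_0^1\|A_x'\|_1dx\le C$, and we may assume $\eta\le1$. For $N\ge1$, separating the terms with $2^j\le N$ gives
\[
A_x'=A_x^{\rm lo}+A_x^{\rm hi},\qquad\|A_x^{\rm lo}\|\le CN/q,\qquad\int_0^1\|A_x^{\rm hi}\|_1dx\le CN^{1-s}.
\]
Let $\Gamma$ be associated with $A_x$ as in \eqref{sylv}, with $g=1/(2q)$, and put $K_x=-\Gamma A_x'$. Consider any family with $\|X_x\|\le6$ and $\|X_x\|_1\le q\delta$, where $\delta\le C$. Optimizing in $N$, we get
\begin{equation}\label{UI}
\int_0^1\big(\|X_xA_x'\|_1+q^{-1}\|[X_x,K_x]\|_1\big)dx\le C\inf_{N\ge1}(N\delta+N^{1-s})\le C\delta^\nu .
\end{equation}

Let $\Pi_i(x)$ be the eigenprojections of $A_x$, and put $z_i(x)=\Tr(\Pi_iZ_x)$. The off-diagonal part $O_x=Z_x-\sum_iz_i\Pi_i$ equals $\Gamma[A_x,Z_x]$. So $\|O_x\|\le6$ and $\|O_x\|_1\le Cq\eta$. First order perturbation theory gives $\Pi_i'=[K_x,\Pi_i]$, and hence
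\[
z_i'=\Tr(\Pi_iZ_x')+\Tr(\Pi_i[O_x,K_x]).
\]
By \eqref{UI}, $\sum_i|z_i(x)-z_i(0)|\le Cq\eta^\nu$ for all $x$. Put $X_x=\sum_i(z_i(x)-z_i(0))\Pi_i(x)$. Since $E_i'=\Tr(\Pi_iA_x')$,
\[
\int_0^1\Tr(Z_xA_x')\,dx=\int_0^1\Tr\big((O_x+X_x)A_x'\big)dx+\sum_iz_i(0)\big(E_i(1)-E_i(0)\big).
\]
The last sum vanishes, because the eigenvalues are ordered and $A_1$ is conjugate to $A_0$. Now apply \eqref{UI} to $O_x$ and to $X_x$.
\end{proof}

\section{Vanishing of the transmission}\label{trans}
In this section $\omega$ is any irrational number.

\begin{prop}\label{zero}
For every bounded interval $I$, $\sigma_L\to0$ in measure on $I\times\T$ as $L\to\infty$.
\end{prop}

The current across $a$ is $\cJ_a=i[T,\chi_a]=S^a\cJ_0S^{-a}$. It is trace class by \eqref{cut}. Its time average is
\[
\overline\cJ(t,\theta)=\frac1t\int_0^te^{iuH(\theta)}\cJ_0e^{-iuH(\theta)}du=\frac1t\big(e^{itH(\theta)}\chi_0e^{-itH(\theta)}-\chi_0\big).
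\]
We deduce Proposition \ref{zero} from the first of the next two lemmas, and the first from the second.

\begin{lem}\label{average}
$\int_\T\|\overline\cJ(t,\theta)\|_1d\theta\to0$ as $t\to\infty$.
\end{lem}

\begin{lem}\label{nocurrent}
Let $Z(\theta)$ be a weakly measurable family with $\|Z(\theta)\|\le1$. Suppose that, almost everywhere, it is covariant and commutes with all $e^{iuH(\theta)}$. Then $\int_\T\Tr(Z(\theta)\cJ_0)\,d\theta=0$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{zero}]
Fix $\theta$ and $t$, and put $F=t^{-1}\int_0^te^{iuH}\chi_0e^{-iuH}du$. Then $F-\chi_0$ is trace class and $i[H,F]=\overline\cJ(t,\theta)$. Let $\Lambda=[a;b)$, $F_\Lambda=\1_\Lambda F\1_\Lambda$ and $G=G_\Lambda$. Below, $o(1)$ refers to $a\to-\infty$, $b\to+\infty$.

Since $\1_{\Lambda^c}F\1_\Lambda=\1_{\Lambda^c}(F-\chi_0)\1_\Lambda$ tends to zero in trace norm,
\[
\|[H_\Lambda,F_\Lambda]\|_1\le\|\overline\cJ(t,\theta)\|_1+o(1).
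\]
By \eqref{tail} and the compactness of $F-\chi_0$, both $\|\Phi_aF_\Lambda\|_2$ and $\|\Phi_b(\1_\Lambda-F_\Lambda)\|_2$ are $o(1)$. Now write
\[
G=G(\1_\Lambda-F_\Lambda)+F_\Lambda G-G[H_\Lambda,F_\Lambda]G .
\]
By Proposition \ref{weak}, for $K\ge1$ and outside a set of energies of measure $C/K$,
\[
\sigma(a,b)\le CK^2\big(\|\overline\cJ(t,\theta)\|_1+o(1)\big).
\]
So for each $\delta>0$,
\[
\limsup|\{E\in I:\sigma(a,b)>\delta\}|\le C\big(\|\overline\cJ(t,\theta)\|_1/\delta\big)^{1/2}.
\]
Integrate in $\theta$, use Fatou's lemma, and let $t\to\infty$. Since $\sigma(a,b)$ has the same distribution as $\sigma_{b-a}$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{average}]
Suppose that the integral tends to $c>0$ along a sequence $t\to\infty$. Put
\[
Z_t(\theta)=\frac1t\int_0^te^{-iuH}\operatorname{sgn}\big(\overline\cJ(t,\theta)\big)e^{iuH}du .
\]
Then $\|Z_t\|\le1$, $\Tr(Z_t\cJ_0)=\|\overline\cJ(t,\theta)\|_1$, and $\|[Z_t,e^{iuH}]\|\le2|u|/t$. The bounded weakly measurable families form the dual of the separable space of integrable trace class valued functions on $\T$. Let $Z$ be a weak-$*$ limit point of $Z_t$. It commutes with the unitary group almost everywhere, and $\int\Tr(Z\cJ_0)d\theta=c$.

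We have $\cJ_a-\cJ_{a+1}=i[H,|\delta_a\rangle\langle\delta_a|]$, and $\delta_a$ lies in the domain of $H$. So $\Tr(Z\cJ_a)$ does not depend on $a$. Hence each family $S^{-a}Z(\theta-a\omega)S^a$ commutes with $H(\theta)$ and has the same mean current $c$. A weak-$*$ limit point of their Ces\`aro means in $a$ keeps these properties and is covariant. This contradicts Lemma \ref{nocurrent}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{nocurrent}]
Fix $L$, let $q>4L$, and take $\ell\in(q/8,q/4]$. Put
\[
\Lambda=[0;q),\qquad\Lambda^+=[-L;q+L),\qquad Y=\1_{\Lambda^+}Z(\theta)\1_\Lambda .
\]
Let $\widetilde V$ be the $q$-periodic potential that agrees with $V(\theta)$ on $\Lambda$, and put $\widetilde H=\widetilde V+T^\ell$. For $\psi$ supported in $[-q;2q)$, define
\[
(\pi_x\psi)(n)=\sum_{m\equiv n\ (\mathrm{mod}\ q)}e^{2\pi imx/q}\psi(m),\qquad n\in\Lambda .
\]
Then $\|\pi_x\|^2\le3$. Whenever both sides are defined, $\pi_xS^q=e^{2\pi ix}\pi_x$ and $\pi_x\widetilde H=A_x\pi_x$, where $A_x=A_q^\ell(\theta,x)$. We apply Proposition \ref{adiabatic} to $Z_x=\pi_xY\pi_x^*$. Call a function of $\theta$ \emph{negligible} if it tends to zero in measure as first $q\to\infty$ and then $L\to\infty$.

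\medskip\noindent\textbf{Step 1: the commutator.}
We have $[A_x,Z_x]=\pi_x[\widetilde H,Y]\pi_x^*$, and the matrix $[\widetilde H,Y]$ is supported in $[-q;2q)^2$. By \eqref{trunc},
\[
\|[\widetilde H,Y]-[H,Y]\|_1\le Cq^{1-s}+\sum_{n\in[-L;L)}|v(\theta+(n+q)\omega)-v(\theta+n\omega)|,
\]
which tends to zero as $q\to\infty$. Since $Z$ commutes with $H$,
\[
i[H,Y]=(\cJ_{-L}-\cJ_{q+L})Z\1_\Lambda+\1_{\Lambda^+}Z(\cJ_0-\cJ_q).
\]
By covariance, the mean trace norm of the first term is at most $2\int\|\cJ_0Z\1_{\{|n|\ge L\}}\|_1d\theta$. This tends to zero as $L\to\infty$.

For the second term, let $D(\theta)=Z(\theta)\cJ_0$, and let $D_L$ be the compression of $D(\theta)$ to $[-L;L)$. Then $Z(\theta)\cJ_q=S^qD(\theta+q\omega)S^{-q}$. So the second term differs from $D_L-S^qD_LS^{-q}$ in trace norm by at most
\[
2\|D(\theta)-D_L\|_1+\|D(\theta+q\omega)-D(\theta)\|_1 .
\]
This is negligible, because $\|q\omega\|_\T\to0$ and translation is continuous in $L^1$. Finally, $\pi_x(D_L-S^qD_LS^{-q})\pi_x^*=0$. Hence $\sup_x\|[A_x,Z_x]\|_1$ is negligible.

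\medskip\noindent\textbf{Step 2: the derivative.}
We have $Z_x'=\pi_xY'\pi_x^*$ with $Y'(m,n)=2\pi iq^{-1}(m-n)Y(m,n)$. Using $\|Z_x'\|_1^2\le q\|Z_x'\|_2^2$ and covariance,
\[
\int_\T\sup_x\big(q^{-1}\|Z_x'\|_1\big)^2d\theta\le C\sum_{|d|\le2q}\frac{d^2}{q^2}\int_\T|Z(\theta)(d,0)|^2d\theta .
\]
The right side tends to zero by dominated convergence.

\medskip\noindent\textbf{Step 3: the current.}
The $(n,m)$ entry of $\pi_x^*A_x'\pi_x$ is $\sum_{d\equiv n-m}2\pi iq^{-1}d\,\phi^\ell_d\,e^{2\pi i(d-n+m)x/q}$. Integration in $x$ keeps only $d=n-m$, so
\[
\int_0^1\Tr(Z_xA_x')\,dx=\frac{2\pi i}q\sum_{m\in\Lambda^+,\ n\in\Lambda}Z(m,n)\,(n-m)\,\phi^\ell_{n-m}.
\]
Consider the contribution of one $W_j$, with Fourier coefficients $\phi_{j,d}$. By \eqref{block} for the symbol $W_j'$, it is bounded by $C\|W_j'\|_{L^1}\le C2^{(1-s)j}$. By covariance, its mean over $\theta$ tends, as $q\to\infty$, to
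\[
2\pi i\sum_dd\,\phi_{j,d}\int_\T Z(\theta)(0,d)\,d\theta=-2\pi\int_\T\Tr\big(Z\,i[T_j,\chi_0]\big)d\theta .
\]
Summing over $j$, the mean of $\int_0^1\Tr(Z_xA_x')dx$ tends to $-2\pi\int\Tr(Z\cJ_0)d\theta$, for every $L$. By Steps 1 and 2 and Proposition \ref{adiabatic}, the same integral is bounded and negligible. So the limit is zero.
\end{proof}

\section{Large deviation theorem}\label{ldt}
We now assume $\tau<\infty$ and upgrade Proposition \ref{zero} to a power law.

\begin{thm}\label{LDT}
Let $I$ be a compact interval and $\eta>0$. There are a compact set $\cE\subset I$ with $|I\setminus\cE|<\eta$ and a constant $c>0$ such that, for all large $L$ and all small $r>0$,
\begin{gather}
\mes\{(E,\theta)\in\cE\times\T:\ \sigma_L>L^{-c}\}\le L^{-c},\label{ld1}\\
|\{E\notin\cE:\ \dist(E,\cE)\le r\}|\le r^c.\label{ld2}
\end{gather}
\end{thm}

The exponent $c$ may be very small. This does no harm, because truncating the hopping improves the decay to any power; see Corollary \ref{fast}. We begin with almost submultiplicativity.

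\begin{lem}\label{glue}
Let $a_0<a_1<\dots<a_M$ have gaps at least $L$, and let $K\ge2$. For each $\theta$, outside a set of energies of measure $CM/K$, we have $\sigma(a_{i-1},a_i)\le K$ for all $i$, and
\[
\sigma(a_0,a_M)\le K^M\prod_{i=1}^M\sigma(a_{i-1},a_i)+MK^{2M}L^{-\kappa}.
\]
For $\sigma^\ell$ with $\ell\le L$, the same holds without the last term.
\end{lem}
\begin{proof}
Let $a<b<d$ have gaps at least $L$. Put $G=G_{[a;d)}$ and split
\[
G=\1_{[a;b)}G\1_{[b;d)}+\1_{[b;d)}G+\1_{[a;b)}G\1_{[a;b)} .
\]
By \eqref{cut} and two uses of the resolvent identity,
\[
\1_{[a;b)}G\1_{[b;d)}=G_{[a;b)}\Phi_b^*\big(-\Omega+\Omega\Phi_bG\Phi_b^*\Omega\big)\Phi_bG_{[b;d)}.
\]
Multiply by $\Phi_a$ on the left and $\Phi_d^*$ on the right. The other two terms then contain $\Phi_a\1_{[b;d)}$ or $\1_{[a;b)}\Phi_d^*$. By \eqref{tail}, these have Hilbert--Schmidt norm at most $CL^{-\kappa}$, and they vanish in the truncated case. Proposition \ref{weak} gives, outside a set of measure $C/K$,
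\[
\sigma(a,b),\ \sigma(b,d)\le K,\qquad\sigma(a,d)\le K\sigma(a,b)\sigma(b,d)+KL^{-\kappa}.
\]
Iterate this with $(a,b,d)=(a_0,a_i,a_{i+1})$.
\end{proof}

Divide $I$ into $L^2$ equal closed cells. Let $\cG(L,\delta)$ be the union of the cells $I'$ such that $\sigma_L\le\delta$ on at least half of $I'\times\T$. Fix an integer $\tau_1>\tau$ and put
\[
A=2\tau_1+2,\qquad N=2A+2,\qquad c_0=\min\Big(\frac12,\frac{\kappa}{N+A+1}\Big).
\]

\begin{lem}\label{step}
There are $\delta_*,C>0$ such that, if $L^{-c_0}\le\delta\le\delta_*$ and $L'\ge L^A$, then
\[
\mes\{(E,\theta)\in\cG(L,\delta)\times\T:\ \sigma_{L'}>\delta^A\}\le C\delta^{1/6}.
\]
\end{lem}
\begin{proof}
Small $\delta_*$ forces $L$ to be large. Put $f=\min\big(1,(2-\sigma_L/\delta)_+\big)$. Then $f=1$ where $\sigma_L\le\delta$, and $f=0$ where $\sigma_L\ge2\delta$.

\medskip\noindent\textbf{Step 1: continuity of $f$ in the mean.}
Let $|h|,|h'|\le(2+|I|)L^{-2}$. On $\Lambda=[0;L)$, put $V=V(\theta)$ and $V'=V(\theta+h)-h'$, and let $G,G'$ be the corresponding Green's functions at $E$. Let $D=(V-i)^{-1}-(V'-i)^{-1}$. Since $v$ is monotone, $(v-i)^{-1}$ has variation at most $\pi+1$ on $\T$. So
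\[
\int_\T\|D\|_1d\theta\le CL(|h|+|h'|)\le C/L .
\]
We have
\[
G-G'=G(V-i)\,D\,(V'-i)G',\qquad G(V-i)=1+(E-i)G-GT_\Lambda,
\]
and a similar formula for $(V'-i)G'$. Let $K\ge1$. By Proposition \ref{weak}, outside a set of $E\in I$ of measure $C/K$,
\[
|\sigma_L(E+h',\theta+h)-\sigma_L(E,\theta)|\le CK^2\|D\|_1 .
\]
Taking $K=(L\delta)^{1/3}$ and using $L\ge\delta^{-2}$, we obtain
\begin{equation}\label{modulus}
\|f(E+h',\theta+h)-f(E,\theta)\|_{L^1(I\times\T)}\le\frac CK+\frac{CK^2}{L\delta}\le C\delta^{1/3}.
\end{equation}

\medskip\noindent\textbf{Step 2: many blocks have small transmission.}
Let $J_i=[(2i-1)L^{A-1};2iL^{A-1})$ for $1\le i\le N$. There is a denominator $q\in[L^2,L^{2\tau_1}]$, and it satisfies $q/\#J_i\le1/L$. Let $\bar f(E)$ be the mean of $f$ over $I'\times\T$, where $I'$ is the cell containing $E$. By Lemma \ref{DK} and \eqref{modulus}, the average of $f(E,\theta+n\omega)$ over $n\in J_i$ is within $C\delta^{1/3}$ of $\bar f$ in $L^1(I\times\T)$. On $\cG(L,\delta)$ we have $\bar f\ge1/2$. So, outside a subset of $\cG(L,\delta)\times\T$ of measure $C\delta^{1/3}$, at least a quarter of the points $n$ of each $J_i$ satisfy $\sigma(n,n+L)\le2\delta$.

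\medskip\noindent\textbf{Step 3: choice of the blocks.}
For each tuple $\mathbf n\in J_1\times\dots\times J_N$, apply Lemma \ref{glue} with $K=\delta^{-1/6}$ to the points
\[
0<n_1<n_1+L<\dots<n_N<n_N+L<L'.
\]
Its exceptional set $\mathcal X_{\mathbf n}\subset\R\times\T$ has measure at most $C\delta^{1/6}$. By Markov's inequality, outside a set of measure $C\delta^{1/6}$, a point $(E,\theta)$ lies in $\mathcal X_{\mathbf n}$ for less than a fraction $4^{-N}$ of the tuples. If it also satisfies the conclusion of Step 2, some tuple has $(E,\theta)\notin\mathcal X_{\mathbf n}$ and $\sigma(n_i,n_i+L)\le2\delta$ for all $i$. Then
\[
\sigma_{L'}\le K^{3N+2}(2\delta)^N+(2N+1)K^{4N+2}L^{-\kappa}\le2^N\delta^{A+2/3}+(2N+1)\delta^{A+1}\le\delta^A .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{LDT}]
Choose $\delta_0\le\delta_*$ small. By Proposition \ref{zero}, there is $L_0\ge\delta_0^{-1/c_0}$ with $|I\setminus\cG(L_0,\delta_0)|<\eta/2$. Put
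\[
L_{k+1}=L_k^A,\qquad\delta_{k+1}=\delta_k^A,\qquad\cG_k=\cG(L_k,\delta_k),\qquad\cE=\bigcap_{k\ge0}\cG_k .
\]
Then $\delta_k=L_k^{-c'}$ for a fixed $c'\in(0,c_0]$. The cells of level $k+1$ refine those of level $k$, so Lemma \ref{step} gives $|\cG_k\setminus\cG_{k+1}|\le C\delta_k^{1/6}$. Hence $|I\setminus\cE|<\eta$ if $\delta_0$ is small.

For $L\in[L_{k+1},L_{k+2})$, Lemma \ref{step} at level $k$ gives \eqref{ld1}. The set $\cG_0\cap\dots\cap\cG_k$ has at most $L_k^2+1$ components, and it exceeds $\cE$ by measure at most $C\delta_k^{1/6}$. So the left side of \eqref{ld2} is at most $2r(L_k^2+1)+C\delta_k^{1/6}$. Choose $k$ with $L_k^3\le1/r<L_{k+1}^3$.
\end{proof}

\begin{cor}\label{fast}
There is $c_1>0$ such that, for every integer $M\ge1$ and all large $\ell$,
\[
\mes\{(E,\theta)\in\cE\times\T:\ \sigma^\ell_{M\ell}>\ell^{-c_1M}\}\le CM\ell^{-c_1}.
\]
\end{cor}
\begin{proof}
The operator $\Phi_a^\ell$ is $\Phi_a$ followed by a projection. So, with $\Lambda=[0;\ell)$,
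\[
\sigma_\ell^\ell\le\sigma_\ell+\|\Phi_0G^\ell_\Lambda(T-T^\ell)G_\Lambda\Phi_\ell^*\|.
\]
Use \eqref{ld1}, \eqref{trunc} and Proposition \ref{weak} with $K=\ell^{(s-1)/3}$. For small $c_1$ this gives $\sigma^\ell_\ell\le\ell^{-2c_1}$ outside a subset of $\cE\times\T$ of measure $\ell^{-2c_1}$. Now apply Lemma \ref{glue} to $M$ consecutive blocks of length $\ell$, with $K=\ell^{c_1}$.
\end{proof}

\section{Localization}\label{loc}
Assume $s>\tau$, and fix $I$ and $\cE$ as in Theorem \ref{LDT}. Choose $p'\in(p,s/\tau-1)$. Then choose $\tau'>\tau$ and $\iota\in(0,1)$ with
\[
s(1-\iota)-\iota\ge(1+p')(1+\iota)\tau' .
\]
Let $Q_0$ be a large denominator, and let $Q_{k+1}$ be the least denominator that is at least $Q_k^{1+\iota}$. Then $Q_{k+1}\le Q_k^{(1+\iota)\tau'}$. Take $\ell_k\in(\frac12Q_k^{1-\iota},Q_k^{1-\iota}]$ and put $b_k=Q_k^\iota\ell_k^{-s}$. Our choices give
\begin{equation}\label{bk}
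Q_k^{-s}\le b_k\le CQ_{k+1}^{-1-p'}.
\end{equation}
We work with the rings $A_k=A^{\ell_k}_{Q_k}(\theta,0)$. Their eigenvectors are normalized and extended by zero to $\Z$.

\subsection{Central and regular eigenvalues}
For an eigenvalue $E$ of $A_k$, put $I_E=[E-\frac1{8Q_k},E+\frac1{8Q_k}]$. These intervals are disjoint by Proposition \ref{repulsion}. We call $E$ \textbf{central} if $\cE$ covers at least half of $I_E$. Most central eigenvectors hardly feel the place where the ring is closed.

\begin{prop}\label{junction}
On average over $\theta$, at most $CQ_k^{1-c}$ central eigenpairs $(E,\psi)$ of $A_k$ satisfy $\|(H^{\ell_k}(\theta)-E)\psi\|>Q_k^{-s}$.
\end{prop}

The proof is postponed to \S\ref{pfjunction}. Put
\[
B_k=T^{\ell_{k+1}}-T^{\ell_k},\qquad\langle\psi\rangle_k=\langle\psi,|B_k|\psi\rangle .
\]

\begin{defn}
For $k\ge1$, an eigenpair $(E,\psi)$ of $A_k$ is \textbf{regular} if the following hold.
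\begin{itemize}
\item[(R1)] $\langle\psi\rangle_{k-1}\le b_{k-1}$ and $\langle\psi\rangle_k\le b_k$.
\item[(R2)] $\sum\langle\psi'\rangle_{k-1}(E'-E)^{-2}\le b_{k-1}Q_k^2$, where the sum is over the other eigenpairs $(E',\psi')$.
\item[(R3)] If $\dist(E,\cE)\le1/Q_{k-1}$, then $E$ is central and $\|(H^{\ell_k}(\theta)-E)\psi\|\le b_k$.
\end{itemize}
Let $P_k$ be the projection onto the span of the eigenvectors that are not regular.
\end{defn}

\begin{lem}\label{count}
$\int_\T\Tr P_k\,d\theta\le CQ_k^{1-c}$.
\end{lem}
\begin{proof}
The operator $|B_j|$ is Toeplitz with symbol $|W^{\ell_{j+1}}-W^{\ell_j}|$, so its diagonal entries are at most $C\ell_j^{-s}$. Summing over the eigenvectors of $A_k$ gives $\sum_\psi\langle\psi\rangle_j\le CQ_k\ell_j^{-s}$. By this and Proposition \ref{repulsion}, the left sides of (R2) sum to at most $CQ_k^3\ell_{k-1}^{-s}$. By Markov's inequality, (R1) or (R2) fails for at most $CQ_kQ_{k-1}^{-\iota}$ eigenpairs.

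Suppose $\dist(E,\cE)\le1/Q_{k-1}$ and $E$ is not central. Then half of $I_E$ lies in the set \eqref{ld2} with $r=2/Q_{k-1}$. So there are at most $CQ_kQ_{k-1}^{-c}$ such $E$. Proposition \ref{junction} counts the other failures of (R3). Finally, $Q_{k-1}$ is at least a fixed positive power of $Q_k$.
\end{proof}

\subsection{Continuation of eigenvectors and proof of Theorem \ref{main}}
We now place $A_k$ on an interval $\Lambda_k=[-a_k;Q_k-a_k)$, by translating the ring with phase $\theta-a_k\omega$. Its potential then agrees with $V(\theta)$ on $\Lambda_k$. The notions above are translated with it.

\begin{lem}\label{continue}
Let $k$ be large and $\dist(\Lambda_k,\Z\setminus\Lambda_{k+1})>\ell_{k+1}$. Let $(E,\psi)$ be a regular central eigenpair of $A_k$. Then one of the following holds.
\begin{itemize}
\item[(1)] $A_{k+1}$ has a regular central eigenpair $(E_*,\psi_*)$ with $\|\psi_*-\psi\|\le CQ_{k+1}^{-p'}$ and $|E_*-E|\le4b_k$.
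\item[(2)] $\|(1-P_{k+1})\psi\|\le CQ_{k+1}^{-p'}$.
\end{itemize}
\end{lem}
\begin{proof}
We have $A_{k+1}\psi=H^{\ell_{k+1}}\psi$. So, by (R3), $(A_{k+1}-E)\psi=B_k\psi+\xi$ with $\|\xi\|\le b_k$. Let $(E_i,\psi_i)$ be the ordered eigenpairs of $A_{k+1}$. By Cauchy--Schwarz and (R1),
\begin{equation}\label{overlap}
|E_i-E|\,|\langle\psi_i,\psi\rangle|\le\big(b_k\langle\psi_i\rangle_k\big)^{1/2}+|\langle\psi_i,\xi\rangle| .
\end{equation}
Let $E_*=E_{i_*}$ be an eigenvalue nearest to $E$, with eigenvector $\psi_*$. Then
\[
|E_i-E|\ge\frac12|E_i-E_*|\ge\frac{|i-i_*|}{4Q_{k+1}} .
\]
Suppose $\psi_*$ is not regular. Every regular $\psi_i$ has $\langle\psi_i\rangle_k\le b_k$, so \eqref{overlap} gives
\[
\sum_{\psi_i\text{ regular}}|\langle\psi_i,\psi\rangle|^2\le C(b_kQ_{k+1})^2.
\]
By \eqref{bk}, this is (2).

Suppose $\psi_*$ is regular. Then (R2) and \eqref{overlap} give the same bound for the sum over all $i\ne i_*$. After adjusting the phase of $\psi_*$, we get $\|\psi_*-\psi\|\le CQ_{k+1}^{-p'}$. Then \eqref{overlap} with $i=i_*$ gives $|E_*-E|\le4b_k$. So $\dist(E_*,\cE)\le\frac1{8Q_k}+4b_k\le\frac1{Q_k}$, and $E_*$ is central by (R3).
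\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal P(\theta)$ be the projection onto the closed span of the eigenfunctions of $H(\theta)$ that satisfy \eqref{decay}. It is covariant. The function $\|(1-\mathcal P)\delta_0\|$ is measurable. Indeed, it is the infimum over $j$ of the distance from $\delta_0$ to the sums of at most $j$ eigenfunctions whose eigenvalues and weighted norms $\|(1+|n|)^p\psi\|$ are bounded by $j$. By compactness, each such distance is lower semicontinuous on our set of phases.

It suffices to prove
\begin{equation}\label{goal}
\int_\T\langle\delta_0,\mathcal P(\theta)\delta_0\rangle\,d\theta=1 .
\end{equation}
Then $\mathcal P=1$ almost everywhere, and the Gram--Schmidt process in each eigenspace gives the basis.

Fix a large $m$ and put $a_m=0$. For $k>m$, choose $a_k$ uniformly in $[0;Q_k)$, independently of each other and of $\theta$. Let $\mathbb E$ denote the average over $\theta$ and all $a_k$. Below, $o(1)$ refers to $m\to\infty$. The nesting hypothesis of Lemma \ref{continue} holds for all $k\ge m$, except with probability at most
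\[
C\sum_{k\ge m}\frac{Q_k+\ell_{k+1}}{Q_{k+1}}=o(1).
\]
When it holds, start a chain $\psi^{(m)},\psi^{(m+1)},\dots$ from each regular central eigenvector of $A_m$. Extend it for as long as alternative (1) of Lemma \ref{continue} holds. All members of a chain are within $o(1)$ of the first. So different chains never merge, and at each level their members are orthonormal.

\medskip\noindent\textbf{Few chains stop.}
If a chain stops at level $k$, alternative (2) gives $\|P_{k+1}\psi^{(m)}\|^2\ge1/2$. The vectors $\psi^{(m)}$ are orthonormal in $\ell^2(\Lambda_m)$. So at most $2\Tr(\1_{\Lambda_m}P_{k+1})$ chains stop at level $k$. Averaging over $a_{k+1}$ and using Lemma \ref{count}, we have $\mathbb E\langle\delta_n,P_{k+1}\delta_n\rangle\le CQ_{k+1}^{-c}$ for every fixed site $n$. The expected number of finite chains is therefore at most $CQ_m\sum_{k>m}Q_k^{-c}=o(Q_m)$.

\medskip\noindent\textbf{Infinite chains give eigenfunctions.}
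Along an infinite chain, the eigenpairs converge to some $(E,\psi)$. By (R3), and since $\|T-T^\ell\|\to0$ and $H(\theta)$ is closed, we have $H(\theta)\psi=E\psi$. The vector $\psi^{(k)}$ vanishes on $|n|\ge Q_k$. So for $Q_k\le R<Q_{k+1}$,
\[
\|\1_{\{|n|\ge R\}}\psi\|\le\|\psi-\psi^{(k)}\|\le CQ_{k+1}^{-p'}\le CR^{-p'} .
\]
This implies \eqref{decay}. The limits of different chains are orthonormal, and each has $\|\1_{\Lambda_m}\psi\|=1-o(1)$.

\medskip\noindent\textbf{Many chains start.}
Take $I=[-M,M]$. At most $8Q_m|I\setminus\cE|$ eigenvalues of $A_m$ with $I_E\subset I$ fail to be central. The hopping part of $A_m$ has norm bounded in terms of $W$ alone. So, by the min-max principle, the expected number of eigenvalues with $I_E\not\subset I$ is at most $Q_m|\{|v|>M-C_W\}|$, with $C_W$ independent of $M$. By Lemma \ref{count}, the expected number of eigenpairs that are not regular is $o(Q_m)$.

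\medskip
Combining these three facts,
\[
\int_\T\langle\delta_0,\mathcal P\delta_0\rangle\,d\theta=\frac1{Q_m}\,\mathbb E\Tr(\1_{\Lambda_m}\mathcal P)\ge1-8|I\setminus\cE|-|\{|v|>M-C_W\}|-o(1).
\]
Let $m\to\infty$. Since $M$ is arbitrary and $|I\setminus\cE|$ can be made arbitrarily small, \eqref{goal} follows.
\end{proof}

\subsection{Proof of Proposition \ref{junction}}\label{pfjunction}
Write $q=Q_k$, $\ell=\ell_k$ and $A=A_k$. In this proof $H,G,\Phi,\sigma$ all carry the superscript $\ell$. Let $L=M\ell$, where $M$ is a fixed integer with $(1-\iota)c_1\kappa_0M>s+2$. We may assume that $q$ is large, so that $q\ge2L+4\ell$.

Put $\Psi=(\Phi_0+\Phi_q)\1_{[0;q)}$. The operators $\Phi_0\1_{[0;q)}$ and $\Phi_q\1_{[0;q)}$ take values in orthogonal subspaces. By \eqref{cut},
\[
A=H_{[0;q)}+\Psi^*\Omega\Psi,\qquad H\1_{[0;q)}=H_{[0;q)}+(\Phi_0^*\Omega\Phi_0+\Phi_q^*\Omega\Phi_q)\1_{[0;q)} .
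\]
So every eigenpair of $A$ satisfies $\|(H-E)\psi\|\le C\|\Psi\psi\|$.

Let $U=[0;L)\cup[q-L;q)$. Then $\Psi=\Psi\1_U$, and the restriction of $A$ to $U$ is
\[
A_U=H_{[0;L)}\oplus H_{[q-L;q)}+\Psi^*\Omega\Psi .
\]
Let $\mathcal X(\theta)$ be the set of energies in $\cE$ at which $\sigma(0,L)$ or $\sigma(q-L,q)$ exceeds $\ell^{-c_1M}$. We discard an eigenvalue $E$ of $A$ in two cases.
\begin{itemize}
\item One of $H_{[0;L)}$, $H_{[q-L;q)}$, $A_U$ has an eigenvalue at distance less than $1/(4q)$ from $E$. By Proposition \ref{repulsion}, this happens for at most $4L\le Cq^{1-\iota}$ values of $E$.
\item $|\mathcal X(\theta)\cap I_E|>1/(8q)$. This happens for at most $8q|\mathcal X(\theta)|$ values of $E$. By Corollary \ref{fast}, that number has mean at most $Cq\ell^{-c_1}$.
\end{itemize}

Let $E$ be central and not discarded. On the disc $|z-E|\le3/(16q)$, the resolvents of the three matrices have norm at most $16q$. Both transmissions are at most $\ell^{-c_1M}$ on a subset of $I_E$ of measure at least $1/(8q)$. Lemma \ref{twoconst}, rescaled by $1/(16q)$, gives at the energy $E$ itself
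\[
\sigma(0,L)+\sigma(q-L,q)\le Cq\,\ell^{-c_1\kappa_0M}.
\]
With $\psi^\circ=\1_{[L;q-L)}\psi$, the eigenvalue equation on $U$ reads
\[
(A_U-E)\1_U\psi=-\1_{[0;L)}\Phi_L^*\Omega\Phi_L\psi^\circ-\1_{[q-L;q)}\Phi_{q-L}^*\Omega\Phi_{q-L}\psi^\circ .
\]
The resolvent identity gives
\[
\Psi(A_U-E)^{-1}=\big(1-\Psi(A_U-E)^{-1}\Psi^*\Omega\big)\big(\Phi_0G_{[0;L)}+\Phi_qG_{[q-L;q)}\big).
\]
Therefore
\[
\|\Psi\psi\|\le Cq\big(\sigma(0,L)+\sigma(q-L,q)\big)\le Cq^2\ell^{-c_1\kappa_0M}=o(q^{-s}),
\]
which proves the proposition.\qed

\section{Sharpness of the threshold}\label{deloc}
Let $\mu_\theta$ be the spectral measure of $\delta_0$ for $H(\theta)$. By covariance, it suffices to study $\mu_\theta$ for almost every $\theta$. We use a category argument in the style of \cite{Sim95}, and then the transport bound of Guarneri, Combes and Last \cite{Las96}.

\begin{proof}[Proof of Theorem \ref{sharp}]
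\textbf{Step 1: no eigenvalues.} Put
\[
R(\phi,t)=\int_\T\int_0^\infty e^{-y}|\langle\delta_0,e^{iytH(\theta)}\delta_0\rangle|^2dy\,d\theta=\int_\T\iint\frac{d\mu_\theta(E)\,d\mu_\theta(E')}{1+t^2(E-E')^2}\,d\theta .
\]
This is continuous in $\phi$, and it dominates $\int\sum_E\mu_\theta(\{E\})^2d\theta$. By Baire's theorem, it suffices to show that the open set $\{\phi:\inf_tR(\phi,t)<\eta\}$ is dense for each $\eta>0$.

Fix $\phi$ and $s<s'<s''<\tau$. There are arbitrarily large $q$ with $\|q\omega\|_\T\le q^{-s''}$. Let $B=S^q+S^{-q}$ and consider $H+aB$ for $0\le a\le q^{-s'}$. Its hopping tends to $\phi$ in $\mathcal A^s$ as $q\to\infty$, uniformly in $a$.

On bounded covariant families, $\operatorname{tr}X=\int\langle\delta_0,X(\theta)\delta_0\rangle d\theta$ is a trace. Put $\|X\|_*=(\operatorname{tr}X^*X)^{1/2}$. Let $H'(\theta)=H(\theta\pm q\omega)$. By Duhamel's formula and cyclicity, for $u\ge0$,
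\[
\|e^{iuH'}-e^{iuH}\|_*^2=2\operatorname{Re}\operatorname{tr}(1-e^{-iuH}e^{iuH'})\le2u\|v(\cdot\pm q\omega)-v\|_{L^1}\le Cuq^{-s''} .
\]
Hence $\|[e^{iuH},B]\|_*\le C(uq^{-s''})^{1/2}$. A second use of Duhamel's formula gives
\[
\|e^{iu(H+aB)}-e^{iuH}e^{iuaB}\|_*\le Cau\,(uq^{-s''})^{1/2}.
\]
Take $t=Mq^{s'}$ and $u=yt$. The right side is at most $C(My)^{3/2}q^{(s'-s'')/2}$.

For every unit vector $\varphi$,
\[
\frac1Y\int_0^Y|\langle\varphi,e^{ibB}\delta_0\rangle|^2db\le w(Y):=\Big\|\frac1Y\int_0^Ye^{ibB}|\delta_0\rangle\langle\delta_0|e^{-ibB}db\Big\|\le1 .
\]
On $\ell^2(q\Z)$, the operator $B$ is the free Laplacian. So $w$ does not depend on $q$, and $w(Y)\to0$ as $Y\to\infty$ by the RAGE theorem. Apply this with $\varphi=e^{-iuH}\delta_0$, which does not depend on $a$. The average over $a\in[0,q^{-s'}]$ of $R(\cdot,t)$ for $H+aB$ is then at most
\[
2\int_0^\infty e^{-y}w(My)\,dy+CM^3q^{s'-s''}.
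\]
This is less than $\eta$ if first $M$ and then $q$ are large. Density follows.

\medskip\noindent\textbf{Step 2: no absolutely continuous spectrum for $s>1$.}
The operator $t\overline\cJ(t,\theta)$ is a difference of two projections, so its norm is at most $1$. By covariance and Lemma \ref{average},
\begin{equation}\label{moment}
\int_\T\sum_n|n|\,|\langle\delta_n,e^{itH}\delta_0\rangle|^2d\theta=\int_\T\|[e^{itH},\chi_0]\|_2^2\,d\theta\le t\int_\T\|\overline\cJ(t,\theta)\|_1d\theta=o(t).
\end{equation}
Let $\psi=\1_\Sigma(H)\delta_0$, where $\mu_\theta$ has a density bounded by $K$ on the Borel set $\Sigma$. By Plancherel's theorem, $\int_\R|\langle\delta_n,e^{iuH}\psi\rangle|^2du\le2\pi K$ for every $n$. For $\eta>0$,
\[
\|\psi\|^2=\langle e^{iuH}\psi,e^{iuH}\delta_0\rangle\le\|\1_{\{|n|\le\eta t\}}e^{iuH}\psi\|+\|\1_{\{|n|>\eta t\}}e^{iuH}\delta_0\| .
\]
Average over $u\in[0,t]$. For large $t$, the first term contributes at most $C(K\eta)^{1/2}$. By \eqref{moment}, the second tends to zero along a sequence $t\to\infty$, for almost every $\theta$ and every $\eta$. Hence $\psi=0$, and $\mu_\theta$ is singular for almost every $\theta$.
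\end{proof}

\begin{thebibliography}{AENSS06}
\bibitem[AENSS06]{AENSS06} M. Aizenman, A. Elgart, S. Naboko, J. Schenker and G. Stolz, Moment analysis for localization in random Schr\"odinger operators, Invent. Math. 163 (2006), 343--413.
\bibitem[BDM83]{BDM83} R. Bhatia, C. Davis and A. McIntosh, Perturbation of spectral subspaces and solution of linear operator equations, Linear Algebra Appl. 52/53 (1983).
\bibitem[BJLP16]{BJLP16} L. Bruneau, V. Jak\v si\'c, Y. Last and C.-A. Pillet, Conductance and absolutely continuous spectrum of 1D samples, arXiv:1504.07285.
\bibitem[BLS83]{BLS83} J. Bellissard, R. Lima and E. Scoppola, Localization in $\nu$-dimensional incommensurate structures, Comm. Math. Phys. 88 (1983).
\bibitem[Cao26]{Cao26} H. Cao, Arithmetic localization for quasiperiodic long-range operators with monotone potentials, arXiv:2610.39448.
\bibitem[CSW26]{CSW26} H. Cao, Y. Shi and P. Wang, Localization for Lipschitz monotone quasi-periodic operators with power-law hopping, arXiv:2611.17799.
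\bibitem[CSZ25]{CSZ25} H. Cao, Y. Shi and Z. Zhang, Localization for Lipschitz monotone quasi-periodic Schr\"odinger operators on $\Z^d$ via Rellich functions analysis, arXiv:2407.01970.
\bibitem[DK05]{DK05} D. Damanik and R. Killip, Ergodic potentials with a discontinuous sampling function are non-deterministic, Math. Res. Lett. 12 (2005).
\bibitem[EK16]{EK16} A. Elgart and A. Klein, An eigensystem approach to Anderson localization, J. Funct. Anal. 271 (2016).
\bibitem[ET72]{ET72} J. Edwards and D. Thouless, Numerical studies of localization in disordered systems, J. Phys. C 5 (1972).
\bibitem[FP84]{FP84} A. Figotin and L. Pastur, An exactly solvable model of a multidimensional incommensurate structure, Comm. Math. Phys. 95 (1984).
\bibitem[GFP82]{GFP82} D. Grempel, S. Fishman and R. Prange, Localization in an incommensurate potential: an exactly solvable model, Phys. Rev. Lett. 49 (1982).
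\bibitem[JiS26]{JiS26} H. Jiang and Y. Shi, All-disorder localization for the one-dimensional Anderson model with power-law hopping, arXiv:2611.02724.
\bibitem[JK19]{JK19} S. Jitomirskaya and I. Kachkovskiy, All couplings localization for quasiperiodic operators with monotone potentials, J. Eur. Math. Soc. 21 (2019).
\bibitem[JK24]{JK24} S. Jitomirskaya and I. Kachkovskiy, Sharp arithmetic localization for quasiperiodic operators with monotone potentials, arXiv:2407.00703.
\bibitem[JLS26]{JLS26} S. Jitomirskaya, N. Levi and T. Stoiber, (Sharp arithmetic) localization beyond transversality, arXiv:2610.17139.
\bibitem[JM99]{JM99} V. Jak\v si\'c and S. Molchanov, Localization for one dimensional long range random Hamiltonians, Rev. Math. Phys. 11 (1999).
\bibitem[JS26]{JS26} S. Jitomirskaya and T. Stoiber, Large gaps and the ten martini problem for monotone quasiperiodic Schr\"odinger operators, arXiv:2611.21544.
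\bibitem[Kac19]{Kac19} I. Kachkovskiy, Localization for quasiperiodic operators with unbounded monotone potentials, J. Funct. Anal. 277 (2019).
\bibitem[KPS25]{KPS25} I. Kachkovskiy, L. Parnovski and R. Shterenberg, Perturbative diagonalization and spectral gaps of quasiperiodic operators on $\ell^2(\Z^d)$ with monotone potentials, arXiv:2408.05650.
\bibitem[Las96]{Las96} Y. Last, Quantum dynamics and decompositions of singular continuous spectra, J. Funct. Anal. 142 (1996).
\bibitem[Shi23]{Shi23} Y. Shi, Localization for almost-periodic operators with power-law long-range hopping: a Nash--Moser iteration type reducibility approach, Comm. Math. Phys. 402 (2023).
\bibitem[Sim85]{Sim85} B. Simon, Almost periodic Schr\"odinger operators IV. The Maryland model, Ann. Physics 159 (1985).
\bibitem[Sim95]{Sim95} B. Simon, Operators with singular continuous spectrum: I. General operators, Ann. of Math. 141 (1995).
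\bibitem[SS89]{SS89} B. Simon and T. Spencer, Trace class perturbations and the absence of absolutely continuous spectra, Comm. Math. Phys. 125 (1989).
\bibitem[SW23]{SW23} Y. Shi and L. Wen, Diagonalization in a quantum kicked rotor model with non-analytic potential, J. Differential Equations 355 (2023).
\end{thebibliography}
\end{document}
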